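\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{example}[equation]{Example}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}

\newcommand{\cat}{\operatorname{CAT}}
\newcommand{\spt}{\operatorname{spt}}
\newcommand{\Prob}{\operatorname{Prob}}
\newcommand{\cU}{\mathcal U}
\newcommand{\cF}{\mathcal F}
\newcommand{\m}{\mathbf m}
\newcommand{\la}{\lambda}
\newcommand{\ga}{\gamma}
\newcommand{\Ga}{\Gamma}
\newcommand{\om}{\omega}

\begin{document}

\title{Conical combings and exactness}
\author{Claude}
\date{Autonomous unpublished manuscript}

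\begin{abstract}
We prove property A for metric spaces which admit a conical combing and are finite dimensional at a single scale. Local finiteness is not required. It follows that Helly groups and systolic groups are exact, with Hilbert compression at least $1/2$. We also deduce that a countable group is exact if it acts with exact vertex stabilizers on a countable $\cat(0)$ complex with finitely many shapes. In particular, all two-dimensional Artin groups are exact.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Overview}
Property A is a non-equivariant form of amenability, introduced by Yu \cite{Yu}. A countable group has it if and only if its reduced $C^*$-algebra is exact, and if and only if it acts amenably on some compact space \cite{HR,GK02,Oz00}. Such groups embed coarsely into Hilbert space and satisfy the Novikov conjecture \cite{Yu,Hig}.

How far non-positive curvature forces property A is a problem which goes back to Gromov's questions on asymptotic dimension and Hilbert space embeddings \cite{Gro}. Curvature alone does not suffice. Kondo found two-dimensional $\cat(0)$ cones which contain expanders \cite{Kon}, see also \cite{EMN}.

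We show here that the only obstruction is local. Under a weak convexity assumption, one bounded cover with finite multiplicity and sufficiently large Lebesgue number already implies property A. For $\cat(0)$ spaces any positive Lebesgue number will do, so the result applies to locally infinite complexes.

The proof resembles the induction on scales by which Huang, Kleiner and Stadler \cite{HKS} show that Morse quasiflats are asymptotically conical. As in their work, an object is carried from an arbitrarily large scale to a fixed one by geodesic contraction, and the errors made on the way are controlled by keeping account of mass. Section~\ref{sec_informal} compares the two arguments.

\subsection{Motivation from group theory}
Two problems motivate this paper.
\begin{enumerate}
\item Are the groups of combinatorial non-positive curvature, such as Helly groups \cite{CCGHO} and systolic groups, exact?
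\item Is the fundamental group of a non-positively curved complex of exact groups exact?
\end{enumerate}
As far as we know, both have been open. The known results use structure beyond convexity. Property A holds for finite dimensional $\cat(0)$ cube complexes \cite{BCGNW,Wri}, buildings \cite{DS}, finite rank coarse median spaces of bounded geometry \cite{SW} and hierarchically hyperbolic groups \cite{BHS}. Recently, the Assouad--Nagata dimension was bounded for $3$-manifolds with a convex geodesic bicombing \cite{PS} and for systolic complexes with almost flat intervals \cite{BCGO}.

Problem (2) has a positive answer for actions on trees \cite{Tu}, finite dimensional $\cat(0)$ cube complexes \cite{GN}, buildings \cite{Lec} and two-dimensional $\cat(-1)$ complexes \cite{HH}. The last case gave exactness of those two-dimensional Artin groups which are of hyperbolic type.

\subsection{The definition of conical combings}
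We isolate the two properties of geodesic contraction that will be used.

\begin{definition}[conical combing]\label{def_combing}
Let $E\ge1$ and $C\ge0$. An \emph{$(E,C)$-conical combing} of a metric space $X$ is a family of maps $h_{p,\la}\colon X\to X$, where $p\in X$ and $\la\in[0,1]$, such that for all $x,y\in X$
\begin{enumerate}
\item $d(h_{p,\la}(x),x)\le(1-\la)\,d(p,x)+C$;
\item $d(h_{p,\la}(x),h_{p,\la}(y))\le E\la\,d(x,y)+C$.
\end{enumerate}
\end{definition}

One should think of $h_{p,\la}(x)$ as the point at parameter $\la$ on a preferred geodesic from $p$ to $x$. We ask for neither equivariance nor consistency. $\cat(0)$ spaces and injective spaces have $(1,0)$-conical combings, and systolic complexes have $(1,C)$-conical combings, see Section~\ref{subsec_examples}.

\begin{definition}\label{def_scale}
A metric space is \emph{finite dimensional at scale $r>0$} if there are $N,D<\infty$ and a cover by non-empty sets of diameter at most $D$, such that no point lies in more than $N$ members, and every closed $r$-ball is contained in a member.
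\end{definition}

\subsection{Statement of results}
We write $B_x(K)$ for the closed ball of radius $K$ around $x$.

\begin{theorem}[property A]\label{thm_main}
Let $X$ be a metric space with an $(E,C)$-conical combing which is finite dimensional at some scale $r>C$. Then there is a constant $a$ with the following property. For every integer $K\ge a$ there are finitely supported probability measures $\mu_x$ on $X$, one for each $x\in X$, such that $\spt\mu_x\subset B_x(K)$ and
\[
\|\sqrt{\mu_x}-\sqrt{\mu_y}\|_2\le\frac{a}{\sqrt K}\,d(x,y)\qquad\text{for all }x,y\in X.
\]
In particular, $X$ has property A.
\end{theorem}

Kondo's examples show that the local assumption cannot be replaced by finite topological dimension. The rate in the theorem gives an effective embedding.

\begin{corollary}\label{cor_hilbert}
For $X$ as in Theorem~\ref{thm_main} there are a Lipschitz map $F$ from $X$ to a Hilbert space and $c>0$ such that
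\[
\|F(x)-F(y)\|\ge c\cdot\frac{\sqrt{d(x,y)}}{\log d(x,y)}
\]
whenever $d(x,y)$ is sufficiently large.
\end{corollary}

The next two theorems answer problems (1) and (2).

\begin{theorem}\label{thm_proper}
Suppose that a group $\Ga$ acts isometrically, metrically properly and coboundedly on a space with a conical combing. Then $\Ga$ is exact and has Hilbert compression at least $1/2$. This applies to all Helly groups and all systolic groups.
\end{theorem}

\begin{theorem}\label{thm_complex}
Let $X$ be a piecewise Euclidean or piecewise hyperbolic $\cat(0)$ simplicial complex with finitely many shapes.
\begin{enumerate}
\item $X$ satisfies the conclusions of Theorem~\ref{thm_main} and Corollary~\ref{cor_hilbert}.
\item Suppose that $X$ has countably many simplices and that a countable group $\Ga$ acts on $X$ by simplicial isometries. If all vertex stabilizers are exact, then $\Ga$ is exact.
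\end{enumerate}
\end{theorem}

The complex may be locally infinite and of any finite dimension. The action need not be proper, cocompact or acylindrical.

\subsection{Immediate consequences and further discussion}
Weak Garside groups of finite type are Helly \cite{HO}, so Theorem~\ref{thm_proper} shows that they are exact. The compression bound also holds for all groups acting geometrically on $\cat(0)$ or Busemann spaces.

A non-positively curved complex of groups is developable, and its fundamental group acts on a $\cat(0)$ complex with the local groups as stabilizers \cite[III.$\mathcal C$.4.17]{BH}. After subdividing, Theorem~\ref{thm_complex} gives the following.

\begin{corollary}
The fundamental group of a finite, non-positively curved complex of countable exact groups is exact. In particular, it satisfies the Novikov conjecture.
\end{corollary}

An Artin group of finite rank acts cocompactly on its modified Deligne complex. The vertex stabilizers are Artin groups of spherical type, which are Garside and hence exact. Charney and Davis conjectured that the Moussong metric on this complex is $\cat(0)$. They proved this in dimension two \cite{CD}, and Charney proved it in the locally reducible case \cite{Cha}.

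\begin{corollary}
Every Artin group of finite rank which satisfies the Charney--Davis conjecture is exact. This includes all two-dimensional and all locally reducible Artin groups.
\end{corollary}

\begin{remark}
We do not prove that the spaces in Theorem~\ref{thm_main} have finite asymptotic dimension, and we do not know whether the exponent $1/2$ is optimal. The factor $\la$ in Definition~\ref{def_combing}(2) is essential to the proof, which therefore does not cover general automatic groups.
\end{remark}

\subsection{Structure of the paper}
Section~\ref{sec_prelim} fixes notation and lists examples. Section~\ref{sec_informal} explains the argument informally. Theorem~\ref{thm_main} is proved in Section~\ref{sec_induction}. Section~\ref{sec_proper} contains the proofs of Corollary~\ref{cor_hilbert} and Theorem~\ref{thm_proper}, and Section~\ref{sec_complexes} that of Theorem~\ref{thm_complex}.

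\section{Preliminaries}\label{sec_prelim}

\subsection{Probability measures}
Let $\alpha,\beta$ be finitely supported probability measures on a set. We regard them as functions, so that $\sqrt\alpha$ and $\sqrt\beta$ are unit vectors in $\ell^2$. Their \emph{common mass}, also known as the Hellinger affinity, is
\[
\m(\alpha,\beta)=\sum_z\sqrt{\alpha(z)\beta(z)}.
\]
We have
\begin{equation}\label{eq_mass}
\|\sqrt\alpha-\sqrt\beta\|_2^2=2-2\,\m(\alpha,\beta).
\end{equation}
Factoring $\alpha-\beta$ and applying the Cauchy--Schwarz inequality gives
\begin{equation}\label{eq_tv}
\|\alpha-\beta\|_1\le2\,\|\sqrt\alpha-\sqrt\beta\|_2.
\end{equation}

\subsection{Property A and exactness}
We say that a metric space $X$ has \emph{property A} if for all $R,\epsilon>0$ there are $K<\infty$ and finitely supported probability measures $\mu_x$ with $\spt\mu_x\subset B_x(K)$, such that $\|\mu_x-\mu_y\|_1<\epsilon$ whenever $d(x,y)\le R$. For discrete spaces of bounded geometry this is equivalent to Yu's definition \cite{HR}.

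For a countable group $\Ga$ with a proper left invariant metric, the following are equivalent \cite[Section 5.1]{BO}: $\Ga$ is exact; $\Ga$ has property A; $\Ga$ acts amenably on some compact Hausdorff space; $\Ga$ acts amenably on its Stone--\v Cech compactification $\beta\Ga$. We will use the following criterion of Ozawa \cite{Oz06}, see also \cite[Proposition 5.2.1]{BO}.

\begin{proposition}\label{prop_ozawa}
Let $\Ga$ be a countable group, $Z$ a compact Hausdorff $\Ga$-space and $V$ a countable $\Ga$-set. Suppose that for every finite $S\subset\Ga$ and every $\epsilon>0$ there is a map $\zeta\colon Z\to\Prob(V)$ such that $z\mapsto\zeta_z(v)$ is Borel for each $v\in V$, and
\[
\max_{s\in S}\,\sup_{z\in Z}\|s\zeta_z-\zeta_{sz}\|_1<\epsilon.
\]
Let $Y$ be a compact Hausdorff $\Ga$-space on which the stabilizer of every $v\in V$ acts amenably. Then $\Ga$ acts amenably on $Z\times Y$.
\end{proposition}

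The \emph{Hilbert compression} of a finitely generated group \cite{GK04} is the supremum of all $\theta$ for which there is a Lipschitz map $F$ to a Hilbert space with $\|F(x)-F(y)\|\ge d(x,y)^\theta$ for large $d(x,y)$.

\subsection{Spaces with conical combings}\label{subsec_examples}

\begin{example}\label{ex_bicombing}
Suppose that geodesics $\sigma_{px}\colon[0,1]\to X$ from $p$ to $x$ have been chosen so that $d(\sigma_{px}(\la),\sigma_{py}(\la))\le\la\,d(x,y)$. Then $h_{p,\la}(x)=\sigma_{px}(\la)$ is a $(1,0)$-conical combing. This covers $\cat(0)$ spaces, Busemann spaces, and the spaces with a convex geodesic bicombing considered in \cite{HKS}. It also covers injective metric spaces \cite[Proposition 3.8]{Lan}. Every Helly group acts properly and cocompactly on a proper injective space \cite{CCGHO}.
\end{example}

\begin{example}\label{ex_systolic}
Let $X$ be the vertex set of a systolic complex with the path metric of the $1$-skeleton. Osajda and Przytycki \cite[Theorem C]{OP} construct geodesic edge paths with the following property, for a universal constant $C$. If $(r_k)_{k=0}^{n}$ and $(r'_k)_{k=0}^{n'}$ are their paths from $p$ to $x$ and to $y$, then
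\[
d(r_{\lfloor\la n\rfloor},r'_{\lfloor\la n'\rfloor})\le\la\,d(x,y)+C\qquad\text{for all }\la\in[0,1].
\]
Choose one such path for each pair $p,x$. Then $h_{p,\la}(x)=r_{\lfloor\la n\rfloor}$ is a $(1,C+1)$-conical combing.
\end{example}

More generally, the geodesic coarsely convex spaces of Fukaya and Oguni \cite{FO} have conical combings.

\section{Informal discussion of the proof of Theorem~\ref{thm_main}}\label{sec_informal}

Suppose we know that $x$ lies in a ball $B_p(H)$ of huge radius. We want to find a ball of fixed radius $K$ which contains $x$, by a random procedure that barely depends on $x$.

Contraction towards $p$ by a factor $\la\sim1/H$ brings $B_p(H)$ to the one scale at which we have a good cover. Choose a member of this cover which contains $h_{p,\la}(x)$, and move the center into it. The new center is closer to $x$, so the radius can be lowered to $H-1$. Since $h_{p,\la}$ shrinks distances by a factor of order $1/H$, the choice can be randomized so that its distribution changes by about $d(x,y)/H$ when $x$ is replaced by $y$. Now repeat from the new center, until the radius is $K$.

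Each step introduces an error, and there is no bound on the number of steps. If the errors are measured in total variation, they add up to $d(x,y)\sum_{H>K}1/H$, which diverges.

The same borderline behavior occurs in \cite[Section 4]{HKS}. There a cycle is contracted through an unbounded number of scales and compared with the slices of a Morse quasiflat, and an induction on their flat distance does not close up. The remedy is to follow the piece of the cycle which matches the quasiflat, and to keep account of its mass.

We do something similar with the itineraries of $x$ and $y$. Instead of their distance in total variation, we follow their common mass $\m$. A step at radius $H$ lowers it by only about $d(x,y)^2/H^2$, so the total loss is of order $d(x,y)^2/K$, whatever the initial radius. The accounting differs from \cite{HKS} in one respect. There each correction costs a definite amount of mass, which bounds the number of corrections. Here a correction is made at every scale, and we bound their total cost.

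That squared Hellinger distances add up along a sequence of random choices is the principle behind Kakutani's theorem on product measures \cite{Kak}. The moving center resembles a Brownian bridge to $x$, or the stochastic localization of Eldan \cite{Eld}.

\section{Induction on scales}\label{sec_induction}

Throughout this section $X$ is a non-empty metric space with an $(E,C)$-conical combing, and $\cU$ is a cover as in Definition~\ref{def_scale}, with constants $r>C$, $N$ and $D$. For each $U\in\cU$ we fix a point $c_U\in U$. We set
\[
L=C+D+1,\qquad b=\frac{2\sqrt{2N}\,EL}{r-C}.
\]
A \emph{weight} on a set $I$ is a finitely supported unit vector in $\ell^2(I)$ with non-negative entries.

\subsection{A single step}

\begin{lemma}[moving the center]\label{lem_step}
Let $p\in X$ and $H\ge L$. Then there is a map $\xi$ from $X$ to the weights on $\cU$ such that
\begin{enumerate}
\item $\|\xi(x)-\xi(y)\|_2\le b\,d(x,y)/H$ for all $x,y\in X$;
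\item if $x\in B_p(H)$ and $\xi_U(x)>0$, then $x\in B_{c_U}(H-1)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Set $\la=L/H$, $h=h_{p,\la}$ and $\rho=(r-C)/(E\la)$. For $U\in\cU$ define
\[
\varphi_U(x)=\min\{\rho,\ d(x,X\setminus h^{-1}(U))\},
\]
where the distance to the empty set is infinite. Each $\varphi_U$ is $1$-Lipschitz, and $\varphi_U(x)>0$ implies $h(x)\in U$. Hence the vector $\varphi(x)=(\varphi_U(x))_{U\in\cU}$ has at most $N$ non-zero entries, and
\[
\|\varphi(x)-\varphi(y)\|_2\le\sqrt{2N}\,d(x,y).
\]
Given $x$, choose $U\in\cU$ containing $B_{h(x)}(r)$. For $y\in B_x(\rho)$ we have $d(h(x),h(y))\le E\la\rho+C=r$. Thus $B_x(\rho)\subset h^{-1}(U)$, so $\varphi_U(x)=\rho$ and $\|\varphi(x)\|_2\ge\rho$.

We define $\xi(x)=\varphi(x)/\|\varphi(x)\|_2$. Then
\[
\|\xi(x)-\xi(y)\|_2\le\frac{2\,\|\varphi(x)-\varphi(y)\|_2}{\|\varphi(x)\|_2}\le\frac{2\sqrt{2N}}{\rho}\,d(x,y)=\frac bH\,d(x,y),
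\]
which is (1). If $x\in B_p(H)$ and $\xi_U(x)>0$, then $h(x)\in U$ and
\[
d(c_U,x)\le D+d(h(x),x)\le D+(1-\la)H+C=H-1.\qedhere
\]
\end{proof}

\subsection{The loss of mass}

\begin{lemma}[mass drop]\label{lem_drop}
Let $\xi,\eta$ be weights on a set $I$. Let $\alpha_i$, for $\xi_i>0$, and $\beta_i$, for $\eta_i>0$, be finitely supported probability measures on $X$. Suppose that $\|\sqrt{\alpha_i}-\sqrt{\beta_i}\|_2\le\delta$ whenever $\xi_i\eta_i>0$. Then $\alpha=\sum_i\xi_i^2\alpha_i$ and $\beta=\sum_i\eta_i^2\beta_i$ satisfy
\[
\|\sqrt\alpha-\sqrt\beta\|_2^2\le\|\xi-\eta\|_2^2+\delta^2.
\]
\end{lemma}

\begin{proof}
Let $J=\{i\in I:\xi_i\eta_i>0\}$. For each $z\in X$, the Cauchy--Schwarz inequality gives
\[
\sqrt{\alpha(z)\beta(z)}\ge\sum_{i\in J}\xi_i\eta_i\sqrt{\alpha_i(z)\beta_i(z)}.
\]
We sum over $z$ and use \eqref{eq_mass} together with $\langle\xi,\eta\rangle\le1$ to obtain
\[
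\m(\alpha,\beta)\ge\sum_{i\in J}\xi_i\eta_i\,\m(\alpha_i,\beta_i)\ge\langle\xi,\eta\rangle\Big(1-\frac{\delta^2}2\Big)\ge\langle\xi,\eta\rangle-\frac{\delta^2}2.
\]
Since $\|\xi-\eta\|_2^2=2-2\langle\xi,\eta\rangle$, the claim follows from \eqref{eq_mass}.
\end{proof}

\subsection{Descending through the scales}

\begin{proposition}\label{prop_balls}
Fix an integer $K\ge L$. For every integer $H\ge K$ and every $p\in X$ there are finitely supported probability measures $\mu^{p,H}_x$, for $x\in B_p(H)$, such that $\spt\mu_x^{p,H}\subset B_x(K)$ and
\begin{equation}\label{eq_induction}
\Big\|\sqrt{\mu^{p,H}_x}-\sqrt{\mu^{p,H}_y}\Big\|_2^2\le b^2\Big(\frac1K-\frac1H\Big)d(x,y)^2
\end{equation}
for all $x,y\in B_p(H)$.
\end{proposition}

\begin{proof}
We use induction on $H$, for all centers $p$ simultaneously. For $H=K$ let $\mu_x^{p,K}$ be the Dirac measure at $p$. It is supported in $B_x(K)$ and does not depend on $x$.

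Let $H>K$, and let $\xi$ be given by Lemma~\ref{lem_step} for $p$ and $H$. For $x\in B_p(H)$ we set
\[
\mu_x^{p,H}=\sum_{U:\ \xi_U(x)>0}\xi_U(x)^2\,\mu_x^{c_U,H-1}.
\]
Every term is defined, by Lemma~\ref{lem_step}(2). The sum is finite, and it is a probability measure supported in $B_x(K)$.

Let $x,y\in B_p(H)$. If $\xi_U(x)\xi_U(y)>0$, then both points lie in $B_{c_U}(H-1)$, and the induction hypothesis applies to them. By Lemma~\ref{lem_drop} and Lemma~\ref{lem_step}(1), the left hand side of \eqref{eq_induction} is at most
\[
b^2\Big(\frac1{H^2}+\frac1K-\frac1{H-1}\Big)d(x,y)^2.
\]
As $\frac1{H^2}\le\frac1{H-1}-\frac1H$, this proves \eqref{eq_induction}.
\end{proof}

It remains to choose the initial ball in a slowly varying way.

\begin{proof}[Proof of Theorem~\ref{thm_main}]
Fix a base point $o\in X$ and an integer $K\ge L$. Put $t(x)=d(o,x)/K$. For integers $j\ge0$ define
\[
\chi_j(x)=\cos\Big(\frac\pi2\,(t(x)-j)\Big)\quad\text{if }|t(x)-j|<1,
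\]
and $\chi_j(x)=0$ otherwise. For $t(x)\in[j,j+1]$ the only possibly non-zero entries of $\chi(x)$ are $\chi_j(x)$ and $\chi_{j+1}(x)$, and they are the cosine and sine of $\frac\pi2(t(x)-j)$. So $\chi(x)$ is a weight, and as a function of $t(x)$ it traces a path of speed $\pi/2$. Hence
\[
\|\chi(x)-\chi(y)\|_2\le\frac{\pi}{2K}\,d(x,y).
\]
If $\chi_j(x)>0$, then $x\in B_o((j+1)K)$. We may therefore define
\[
\mu_x=\sum_{j:\ \chi_j(x)>0}\chi_j(x)^2\,\mu_x^{o,(j+1)K}.
\]
This is a finitely supported probability measure on $B_x(K)$. Lemma~\ref{lem_drop} and Proposition~\ref{prop_balls} give
\[
\|\sqrt{\mu_x}-\sqrt{\mu_y}\|_2^2\le\Big(\frac{\pi^2}{4K^2}+\frac{b^2}K\Big)d(x,y)^2\le\frac{b^2+3}{K}\,d(x,y)^2.
\]
The theorem holds with $a=\max\{L,\sqrt{b^2+3}\}$. Property A follows from \eqref{eq_tv} by taking $K$ large.
\end{proof}

\section{Hilbert embeddings and proper actions}\label{sec_proper}

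\begin{proof}[Proof of Corollary~\ref{cor_hilbert}]
We use the standard passage from property A to an embedding \cite{Yu,GK04}. Choose $k_0\ge1$ with $2^{k_0}\ge a$. For $k\ge k_0$ let $(\mu^k_x)$ be the measures from Theorem~\ref{thm_main} for $K=2^k$. Fix $o\in X$ and set
\[
F(x)=\bigoplus_{k\ge k_0}\frac{2^{k/2}}{k}\Big(\sqrt{\mu^k_x}-\sqrt{\mu^k_o}\Big)\in\bigoplus_{k\ge k_0}\ell^2(X).
\]
The $k$-th summand is $(a/k)$-Lipschitz and vanishes at $o$. So $F$ is well defined and Lipschitz.

Suppose $d(x,y)>2^{k_0+1}$, and let $k$ be maximal with $d(x,y)>2^{k+1}$. Then $\mu^k_x$ and $\mu^k_y$ have disjoint supports, so
\[
\|F(x)-F(y)\|\ge\sqrt2\cdot\frac{2^{k/2}}k.
\]
Since $2^k\ge d(x,y)/4$ and $k\le\log_2d(x,y)$, the claim follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm_proper}]
Let $\Ga$ act on a space $X$ with an $(E,C)$-conical combing. Fix $o\in X$ and $R_0$ such that the balls $B_{\ga o}(R_0)$ cover $X$. By metric properness, the set $\Ga_R=\{\ga\in\Ga:d(o,\ga o)\le R\}$ is finite for every $R$.

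Let $r=C+1$ and consider the balls $B_{\ga o}(R_0+r)$, $\ga\in\Ga$. Every $r$-ball lies in one of them, and no point lies in more than $|\Ga_{2R_0+2r}|$ of them. Thus $X$ is finite dimensional at scale $r$, and Theorem~\ref{thm_main} applies.

Next we check that $X$ is geodesic on a large scale. Suppose $d(p,x)\ge r$, and let $\la=r/d(p,x)$ and $p'=h_{p,\la}(x)$. Then $d(p',x)\le d(p,x)-1$, and
\[
d(p,p')\le d(p,h_{p,\la}(p))+d(h_{p,\la}(p),h_{p,\la}(x))\le2C+Er.
\]
Iterating, we join $p$ to $x$ by at most $d(p,x)+1$ steps of uniformly bounded length. By the \v Svarc--Milnor argument, $\Ga$ is finitely generated and the orbit map is a quasi-isometry.

Choose $\pi\colon X\to\Ga$ with $d(\pi(x)o,x)\le R_0$ for all $x$. The measure $\pi_*\mu_{\ga o}$ is supported in $\ga\,\Ga_{K+R_0}$. By \eqref{eq_tv},
\[
\|\pi_*\mu_{\ga o}-\pi_*\mu_{\ga so}\|_1\le\frac{2a}{\sqrt K}\,d(o,so)\qquad\text{for all }\ga,s\in\Ga.
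\]
So $\Ga$ has property A and is exact. Composing the orbit map with the map from Corollary~\ref{cor_hilbert} shows that the compression is at least $1/2$.

Helly groups and systolic groups admit the required actions by Examples~\ref{ex_bicombing} and~\ref{ex_systolic}.
\end{proof}

\section{Groups acting on $\cat(0)$ complexes}\label{sec_complexes}

Let $X$ be as in Theorem~\ref{thm_complex}, with vertex set $V$. It is complete and has finite dimension $n$ \cite[Chapter I.7]{BH}. For $v\in V$ let $t_v\colon X\to[0,1]$ be the barycentric coordinate of $v$. On a hyperbolic simplex it is defined in the hyperboloid model, by writing a point as a positive multiple of a convex combination of the vertices. Simplicial isometries $\ga$ satisfy $t_{\ga v}(\ga x)=t_v(x)$.

\subsection{Property A for the complex}

\begin{proof}[Proof of Theorem~\ref{thm_complex}(1)]
There are only finitely many shapes, so all $t_v$ are $\Lambda$-Lipschitz on each simplex, for a uniform $\Lambda>0$. Since $X$ carries the induced length metric, they are $\Lambda$-Lipschitz on $X$.

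The open stars $\{t_v>0\}$ have uniformly bounded diameter, and each point lies in at most $n+1$ of them. Every $x$ satisfies $t_v(x)\ge1/(n+1)$ for some $v$. The star of this vertex contains $B_x(r)$ for $r=1/(2\Lambda(n+1))$. Thus $X$ is finite dimensional at scale $r>0$. It has a $(1,0)$-conical combing by Example~\ref{ex_bicombing}, so Theorem~\ref{thm_main} and Corollary~\ref{cor_hilbert} apply.
\end{proof}

\subsection{Limits of distance functions}
From now on $X$ has countably many simplices, so it is separable. We fix a base point $o$.

Balls in $X$ need not be compact, so the measures from Theorem~\ref{thm_main} may have no limits in $X$. We take limits in a space of convex functions instead, and return to $X$ by passing to minima. Let $\cF$ be the set of $1$-Lipschitz functions $f\colon X\to[0,\infty)$ such that
\begin{equation}\label{eq_convex}
f(z)^2\le\tfrac12f(x)^2+\tfrac12f(y)^2-\tfrac14d(x,y)^2
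\end{equation}
whenever $z$ is the midpoint of $x$ and $y$. We give $\cF$ the topology of pointwise convergence. Isometries of $X$ act on $\cF$ by the homeomorphisms $f\mapsto f\circ\ga^{-1}$. By the $\cat(0)$ inequality, $\iota(p)=d(p,\cdot)$ defines an equivariant map $\iota\colon X\to\cF$.

\begin{lemma}\label{lem_min}
\leavevmode
\begin{enumerate}
\item For each $R\ge0$, the set $\cF_R=\{f\in\cF:f(o)\le R\}$ is compact and metrizable.
\item Every $f\in\cF$ attains its minimum at a unique point $q(f)$. The map $q\colon\cF\to X$ is equivariant and Borel.
\end{enumerate}
\end{lemma}

\begin{proof}
The set $\cF_R$ is closed in $\prod_{x\in X}[0,R+d(o,x)]$, hence compact. Let $(x_i)$ be a dense sequence in $X$. The functions in $\cF$ are $1$-Lipschitz, so the topology is that of convergence at the points $x_i$. This proves (1).

Put $I(f)=\inf_Xf^2=\inf_if(x_i)^2$, which is a Borel function of $f$. By \eqref{eq_convex},
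\[
d(x,y)^2\le2\big(f(x)^2-I(f)\big)+2\big(f(y)^2-I(f)\big).
\]
Hence every minimizing sequence is Cauchy, and $f$ has a unique minimum point. Uniqueness implies equivariance. Let $q_k(f)=x_i$, where $i$ is the least index with $f(x_i)^2<I(f)+1/k$. The maps $q_k$ are Borel and converge pointwise to $q$.
\end{proof}

\subsection{Exactness}

\begin{proof}[Proof of Theorem~\ref{thm_complex}(2)]
We verify the assumptions of Proposition~\ref{prop_ozawa} for $Z=Y=\beta\Ga$, with the action by left translation, and for the vertex set $V$.

Let $\Ga_v$ be a vertex stabilizer. A choice of coset representatives gives a $\Ga_v$-equivariant map $\Ga\to\Ga_v$, which extends to a continuous equivariant map $\beta\Ga\to\beta\Ga_v$. As $\Ga_v$ is exact, it acts amenably on $\beta\Ga_v$, and therefore on $Y$.

Now let $S\subset\Ga$ be finite and $\epsilon>0$. Put $R=\max_{s\in S}d(o,so)$. Choose an integer $K\ge a$ so large that $\epsilon'=2aR/\sqrt K<\epsilon$, and let $(\mu_x)$ be the corresponding measures from part (1). For $g\in\Ga$ define
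\[
\nu_g=\iota_*\big(g_*\mu_{g^{-1}o}\big).
\]
The measure $g_*\mu_{g^{-1}o}$ is supported in $B_o(K)$, so $\nu_g\in\Prob(\cF_K)$. For $s\in S$, the measures $\nu_{sg}$ and $s_*\nu_g$ are the images of $\mu_{g^{-1}s^{-1}o}$ and $\mu_{g^{-1}o}$ under the same map $\iota\circ sg$. By \eqref{eq_tv}, their distance in the total variation norm satisfies
\begin{equation}\label{eq_almost}
\|\nu_{sg}-s_*\nu_g\|\le\frac{2a}{\sqrt K}\,d(s^{-1}o,o)\le\epsilon'.
\end{equation}

By Lemma~\ref{lem_min}(1), $\Prob(\cF_K)$ is compact in the weak-$*$ topology. So $g\mapsto\nu_g$ extends to a continuous map $\om\mapsto\nu_\om$ on $\beta\Ga$. For $s\in S$, both $\nu_{s\om}$ and $s_*\nu_\om$ are measures on the compact metrizable space $\cF_{K+R}$. If $\psi$ is a continuous function on this space with $|\psi|\le1$, then
\[
\om\longmapsto\int\psi\,d\nu_{s\om}-\int\psi\,d(s_*\nu_\om)
\]
is continuous on $\beta\Ga$. By \eqref{eq_almost} its absolute value is at most $\epsilon'$ on the dense subset $\Ga$, hence everywhere. Taking the supremum over $\psi$, we obtain $\|\nu_{s\om}-s_*\nu_\om\|\le\epsilon'$ for all $\om\in\beta\Ga$.

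Finally, we define
\[
\zeta_\om(v)=\int_{\cF_K}t_v(q(f))\,d\nu_\om(f).
\]
Since $V$ is countable and $\sum_vt_v=1$, we have $\zeta_\om\in\Prob(V)$. The integrand is a bounded Borel function by Lemma~\ref{lem_min}(2). Integration of such a function is a Borel function on $\Prob(\cF_K)$, so $\om\mapsto\zeta_\om(v)$ is Borel. By equivariance of $q$ and of the barycentric coordinates,
\[
\|\zeta_{s\om}-s\zeta_\om\|_1\le\int\sum_{v\in V}t_v(q(f))\,d|\nu_{s\om}-s_*\nu_\om|(f)\le\epsilon'<\epsilon
\]
for all $s\in S$ and $\om\in\beta\Ga$.

Proposition~\ref{prop_ozawa} now shows that $\Ga$ acts amenably on the compact space $\beta\Ga\times\beta\Ga$. Hence $\Ga$ is exact.
\end{proof}

\end{document}
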